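\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\boldsymbol\Pi}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\avg}[1]{\langle #1\rangle}
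\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spec}{Spec}

\title{\textbf{Bulk universality for non-Hermitian random matrices\\ with deformation and variance profile}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of $X+A$ on the scale of their spacing, where $X$ is an $n\times n$ matrix with independent centered entries and $A$ is any deterministic matrix of bounded norm. The variances of the entries need no regularity and may vanish on macroscopic blocks. We prove that the rescaled eigenvalue process in the bulk converges to the complex Ginibre process or, for real matrices at real points, to the real Ginibre process. The proof resamples the smallest singular values and singular vectors of one Schur complement.
\end{abstract}

\section{Introduction}

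On the scale $n^{-1/2}$ of their spacing, the bulk eigenvalues of an $n\times n$ matrix with i.i.d.\ complex Gaussian entries of variance $1/n$ converge to the Ginibre point process \cite{Gin}. For real Gaussian entries the same process appears away from the real axis, and a Pfaffian process appears on it \cite{BS}. These limits do not depend on the entry distribution. Tao and Vu \cite{TV} proved this when the first four moments are Gaussian. That condition was removed by Maltsev and Osman \cite{MO} for complex matrices, and by Osman \cite{Osm} and Dubova and Yang \cite{DY} for real ones.

Here we allow every entry to have its own mean and variance. Thus we study $X+A$, where $A$ is deterministic and $X$ has independent centered entries with variance profile $S=(\E|x_{ij}|^2)_{i,j}$. For $A=0$ the eigenvalue density was determined in \cite{CHNR,AEK}. For diagonal $A$ and piecewise H\"older continuous profiles, which may vanish on macroscopic blocks, Alt and Kr\"uger \cite{AK} found the limiting spectral measure and showed that its support is the asymptotic pseudospectrum. In \cite{AKB} they analysed its density and stated the expectation that local universality extends to matrices with a variance profile. Hermitian counterparts of this statement are proved in \cite{AjEK,BEYY}.

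When $S$ is constant and the entries are complex Gaussian, Ginibre statistics in the bulk of $X+A$ are known under various conditions on $A$ \cite{MO,Zha,ASS}. Edge universality for deformed i.i.d.\ matrices is proved in \cite{CCEJ}. For non-constant $S$, the only result on bulk universality we know of is the recent work of Han \cite{Han}. It treats the Gaussian periodic band matrix with three blocks of width $W$ in each block row, and it reaches the optimal range $W\gg\sqrt n$.

Our main result is bulk universality for the whole class of profiles and deformations of \cite{AK}, with general real or complex entries. It also holds well beyond that class. The matrix $A$ need not be diagonal or normal, neither $A$ nor $S$ needs any regularity, and no hypothesis on the smallest singular value is made.

The proofs in \cite{MO,Osm,DY} start from integral formulas for matrices with an i.i.d.\ Gaussian component in all entries. If $S$ has zero blocks, there is no such component. We use a Gaussian component in one diagonal block only, and we condition on everything except the $n^{1/10}$ smallest singular values and vectors of the Schur complement onto that block. The Gaussian density is almost constant in the remaining variables. Hence these singular vectors are almost Haar distributed in their span, and a monotonicity argument identifies the law of the singular values. Up to a zero-free factor, the rescaled characteristic polynomial then converges to
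\begin{equation}\label{eq:field}
f(w)=\lim_{l\to\infty}\det\big(\delta_{jk}-w\,\Gamma_{jk}/\mu_j^\infty\big)_{j,k=1}^l ,
\end{equation}
where $(\mu_j^\infty)$ is the hard edge process and the $\Gamma_{jk}$ are independent standard Gaussians. This limit does not depend on the model, so its zeros form the Ginibre process.

Several ingredients come from earlier work. The function \eqref{eq:field} and its expansion in principal minors appear in Vianna's study \cite{Via} of ratios of random matrices, where $\Gamma$ comes from the second matrix. The reduction to a block, and the estimate that makes it effective, have Hermitian predecessors in \cite{BEYY}. Conditioning on all but a few particles is a standard tool for log-gases \cite{BEY}. We also use the method of characteristics, as in \cite{vSW,CES}, and the comparison techniques of \cite{EYY,TV}.

\section{Main results}

All matrices may depend on $n$. The constants $c$, $C_\nu$ and $K$ in the following assumptions do not.

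\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} \emph{Independent, centered entries:} The entries of $X\in\CC^{n\times n}$ are independent, $\E x_{ij}=0$ and $\E|x_{ij}|^\nu\le C_\nu n^{-\nu/2}$ for all $\nu\in\mathbb N$. We put $s_{ij}=\E|x_{ij}|^2$ and $S=(s_{ij})$.
\item\label{A2} \emph{Block-primitive lower bound:} There are a partition $\{1,\dots,n\}=I_1\cup\dots\cup I_K$ with $|I_k|\ge cn$ and a primitive matrix $(z_{kl})\in\{0,1\}^{K\times K}$ with $z_{kk}=1$ such that $s_{ij}\ge cz_{kl}/n$ for $i\in I_k$, $j\in I_l$.
\item\label{A3} \emph{Bounded deformation:} $A\in\CC^{n\times n}$ is deterministic and $\|A\|\le1/c$.
\item\label{A4} \emph{Symmetry class at the point $\zeta\in\CC$:} One of the following holds.

(C) $|\E x_{ij}^2|\le(1-c)s_{ij}$ for all $i,j$.

(R1) $X$ and $A$ are real and $\zeta\in\R$.

(R2) $X$ and $A$ are real and $|\im\zeta|\ge c$.
\end{enumerate}

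Write $\bH(Y)=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$ for the Hermitization of $Y$ \cite{Gir}. We identify vectors with diagonal matrices and denote the normalized trace by $\avg{\cdot}$. For $\zeta\in\CC$ and $\eta>0$ the \emph{Dyson equation}
\begin{equation}\label{eq:dyson}
M=(\bH(A-\zeta)-\ii d)^{-1},\qquad d=\eta+\bH(S)v,\qquad M_{xx}=\ii v_x\quad(1\le x\le 2n)
\end{equation}
has a unique solution $v=v(\zeta,\eta)\in(0,\infty)^{2n}$ by \cite[Theorem~2.1]{HRS}. For diagonal $A$ it is the equation used in \cite{AK}.

\begin{definition}
The \emph{self-consistent spectral measure} and, for $\kappa>0$, the \emph{bulk} are
\[
\sigma^{(n)}=-\frac1{2\pi}\Delta_\zeta\int_0^\infty\Big(\avg{v(\zeta,\eta)}-\frac1{1+\eta}\Big)\dd\eta,\qquad
\mathbb B_\kappa=\Big\{|\zeta|\le\kappa^{-1}:\limsup_{\eta\downarrow0}\avg{v(\zeta,\eta)}\ge\kappa\Big\}.
\]
\end{definition}

Proposition~\ref{pro:density} below shows that near $\mathbb B_\kappa$ the measure $\sigma^{(n)}$ has a smooth density $\sigma^{(n)}(\zeta)$, which lies between two positive constants. Let $\Gin_1$ and $\Gin_2$ be the limits of the eigenvalue point processes of $n\times n$ matrices with i.i.d.\ standard real and complex Gaussian entries, respectively \cite{BS,Gin}. In particular, $\Gin_2$ is determinantal with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$.

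\begin{theorem}[Bulk universality]\label{thm:main}
Fix $\kappa>0$, let $\zeta=\zeta_n\in\mathbb B_\kappa$ and assume \ref{A1}--\ref{A4}. Put $\beta=1$ in case \textup{(R1)} and $\beta=2$ in the cases \textup{(C)} and \textup{(R2)}. Then
\begin{equation}\label{eq:main}
\sum_{\xi\in\spec(X+A)}\delta_{\sqrt{\pi n\sigma^{(n)}(\zeta)}\,(\xi-\zeta)}\longrightarrow\Gin_\beta\qquad(n\to\infty)
\end{equation}
in distribution for the vague topology. Eigenvalues are counted with algebraic multiplicity.
\end{theorem}

In \cite{AK} one has $A_{ij}=a(i/n)\delta_{ij}$ and $s_{ij}=s(i/n,j/n)/n$, where $s$ is block-primitive and $a$, $s$ are piecewise $1/2$-H\"older continuous. Let $\sigma$ be the limiting spectral measure. Let $\mathbb S$ be the set of $\zeta$ for which the average of the solution of the limiting Dyson equation has a positive limit as $\eta\downarrow0$. By \cite[Theorem~2.2 and Section~5]{AKB}, $\mathbb S$ is open, its closure is the support of $\sigma$, and $\sigma$ has a positive continuous density on $\mathbb S$.

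\begin{corollary}\label{cor:AK}
In this setting, fix $\zeta\in\mathbb S$ and assume \ref{A1} and \ref{A4}. Then \eqref{eq:main} holds with $\sigma(\zeta)$ in place of $\sigma^{(n)}(\zeta)$.
\end{corollary}

Both results are proved in Section~\ref{sec:proof}.

\begin{remark}[Scope]
The entries may be discrete. Assumption \ref{A2} holds whenever $s_{ij}\ge c/n$ for $|i-j|\le cn$, whatever the other variances are. The theorem gives the joint limit law of eigenvalue counts in microscopic discs. We do not claim convergence of their moments, and we treat neither the spectral edge nor band widths $o(n)$.
\end{remark}

\subsection{Notations}

We always take $n$ large. The relations $\lesssim$, $\gtrsim$, $\sim$ and $O(\cdot)$ hide positive constants that depend only on $\kappa$, the constants in the assumptions and other fixed quantities. An event has \emph{very high probability} if its complement has probability $O(n^{-D})$ for every fixed $D$. We write $f\prec g$ or $f=O_\prec(g)$ if $|f|\le n^\eps g$ with very high probability for every fixed $\eps>0$. For a matrix $F$, the notation $F=O_\prec(g)$ means $\mathbf x^*F\mathbf y\prec g$ uniformly in deterministic unit vectors. Singular values $\mathrm s_1(Y)\le\mathrm s_2(Y)\le\dots$ are listed increasingly, and $\|Y\|_\HS^2=\Tr Y^*Y$.

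\section{Dyson equation and self-consistent density}

In this section we assume \ref{A1}--\ref{A3}, $|\zeta|\lesssim1$ and $0<\eta\lesssim1$. Put $a=A-\zeta$, $\bS=\bH(S)$, $v=(v_1,v_2)$, $d=(d_1,d_2)$ and $e=(1,\dots,1,-1,\dots,-1)\in\R^{2n}$. Then $M^*=-eMe$ and $\im M=MdM^*$. The diagonal blocks of $M$ are $\ii P_M$ and $\ii Q_M$, where
\[
P_M=(d_1+ad_2^{-1}a^*)^{-1},\qquad Q_M=(d_2+a^*d_1^{-1}a)^{-1}.
\]
In particular $vd\le1$. For arbitrary $d\in(0,\infty)^{2n}$ the Cauchy--Binet formula gives
\begin{equation}\label{eq:F}
F(\zeta,d):=\log|\det(\bH(a)-\ii d)|=\log\sum_{|I|=|J|}|\det a_{IJ}|^2\prod_{i\notin I}d_{1i}\prod_{j\notin J}d_{2j}.
\end{equation}
Hence $F$ is increasing in $d$ and convex in $\log d$, and $(\zeta,\alpha)\mapsto F(\zeta,d\exp(\alpha+\bar\alpha))$ is plurisubharmonic on $\CC\times\CC^{2n}$. Moreover, $F$ is invariant under $d\mapsto d\exp(xe)$ for $x\in\R$. At the solution of \eqref{eq:dyson} we have $\nabla_dF=v$. The invariance gives $\avg{edv}=0$, that is, $\avg{ev}=0$.

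\begin{lemma}[Bounds on $v$]\label{lem:apriori}
We have $\avg v\lesssim1$, $d_x\sim\eta+\avg v$ and $v_x\gtrsim\eta+\avg v$. If $\avg v\gtrsim1$, then $v_x\sim d_x\sim1$, $P_M,Q_M\gtrsim1$ and $\|M\|\lesssim1$.
\end{lemma}

\begin{proof}
By convexity, $vd\le1$ and $x\log x\ge-1$,
\[
F(\zeta,d)\le F(\zeta,1)+\sum_xv_xd_x\log d_x\le F(\zeta,1)-\eta\sum_xv_x\log v_x-\sum_{i,j}s_{ij}v_{1i}v_{2j}\log(v_{1i}v_{2j})\le Cn.
\]
Let $x_k$ be the average of $v_1$ over $I_k$. Hadamard's inequality, Jensen's inequality and \ref{A2} give
\[
F(\zeta,d)=\sum_j\log d_{2j}-\log\det P_M\ge\sum_j\log\frac{d_{2j}}{v_{1j}}\ge\sum_l|I_l|\log\frac{\max\{x_k:z_{kl}=1\}}{x_l}-Cn.
\]
Each term of the last sum is nonnegative, since $z_{ll}=1$. Thus $x_k\lesssim x_l$ whenever $z_{kl}=1$, and by primitivity all $x_k$ are comparable to $\avg{v_1}=\avg v$. The same holds for $v_2$. Therefore $d_x\sim\eta+\avg v$, and $vd\le1$ yields $\avg v\lesssim1$. The other claims follow from the formulas for $P_M$, $Q_M$ and from $\|M\|\le1/\min d$.
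\end{proof}

Put $\mathsf T_{xy}=|M_{xy}|^2$. Then $\mathsf Td=v$ and $M_{xy}M_{yx}=-(e\mathsf Te)_{xy}$. Since $e\bS=-\bS e$, the linearization of \eqref{eq:dyson} in the variable $ev$ is $1-\mathsf T\bS$. As in \cite{AEK}, the constraint $\avg{ev}=0$ removes its unstable direction.

\begin{lemma}[Stability]\label{lem:stab}
If $\avg v\gtrsim1$, then $\|y\|_\infty\lesssim\|(1-\mathsf T\bS)y\|_\infty+|\avg y|$ for all $y\in\CC^{2n}$.
\end{lemma}

\begin{proof}
We may assume that $y$ is real, $\avg y=0$, and $f=y/v$ satisfies $\max f=\|f\|_\infty=1$. The matrix $\mathcal P=v^{-1}\mathsf T\bS v$ has nonnegative entries and row sums less than one, because $\mathsf T(d-\eta)<v$. Entrywise $\mathcal P\gtrsim\bS$, because $\mathsf T_{xx}=v_x^2$. The bipartite graph on $2K$ blocks defined by $(z_{kl})$ is connected, so all entries of $\mathcal Q=((1+\mathcal P)/2)^{2K}$ are $\gtrsim1/n$. As $\avg{1-f}\gtrsim\avg{v(1-f)}=\avg v$, we get $\mathcal Qf\le1-\mathcal Q(1-f)\le1-c'$ with $c'\sim1$. Hence $c'\le\|f-\mathcal Qf\|_\infty\le K\|(1-\mathcal P)f\|_\infty$.
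\end{proof}

Define $\cU(\zeta,\eta)=n^{-1}(F(\zeta,d)-\frac12v^T\bS v)$. Using $\nabla_dF=v$ we find
\begin{equation}\label{eq:dU}
\partial_\eta\cU=2\avg v,\qquad n\,\partial_\zeta\cU=F_\zeta=-\Tr M_{21},
\end{equation}
where $M_{21}$ is the lower left block. Since $\cU-2\log\eta\to0$ as $\eta\to\infty$, it follows that $\sigma^{(n)}=\pi^{-1}\partial_\zeta\partial_{\bar\zeta}\,\cU(\cdot,0)$.

\begin{proposition}[Density in the bulk]\label{pro:density}
Let $\zeta_0\in\mathbb B_\kappa$. There is $c_*\sim1$ such that the following holds for $|\zeta-\zeta_0|\le c_*$.
\begin{enumerate}[label=(\roman*)]
\item We have $\avg v\sim1$. This remains true for data $A'$ and $s'_{ij}\ge0$ with $\|A'-A\|+n\max|s'_{ij}-s_{ij}|\le c_*$.
\item The derivatives of $\cU$ of each fixed order are $O(1)$, and $\sigma^{(n)}(\zeta)\sim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\eta>0$ the matrix $1-\mathsf T\bS$ is invertible, so $v$ is smooth in $(\zeta,\eta,A,nS)$. On the set where $\avg v\ge\kappa/4$, its derivative $\dot v$ in a direction of size one satisfies $\|(1-\mathsf T\bS)e\dot v\|_\infty\lesssim1$ and $\avg{e\dot v}=0$. Thus $\|\dot v\|_\infty\lesssim1$ there, and higher derivatives are bounded inductively in the same way. This proves (i) for $\eta\le c_*$. For $\eta\ge c_*$ we use $v\gtrsim\eta$. In particular, $v$, $M$ and $\cU$ extend smoothly to $\eta=0$.

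It remains to bound $\sigma^{(n)}$ from below. Set $\eta=0$, $p=\partial_\zeta d/d$, $q=\partial_\zeta v/v$, $g_x=d_xF_{\zeta d_x}$ and $\mathsf N_{xy}=d_xd_yF_{d_xd_y}$. Let $\|\alpha\|_*^2=\sum_xv_xd_x|\alpha_x|^2$. Differentiating \eqref{eq:dU} and $v=\nabla_dF$ gives
\[
\pi n\sigma^{(n)}=F_{\zeta\bar\zeta}+p^*g,\qquad vd\,q=g+\mathsf Np.
\]
Since $\sum_y|\mathsf N_{xy}|=d_x(\mathsf Td)_x=v_xd_x$, we have $\alpha^*\mathsf N\alpha\le\|\alpha\|_*^2$. The Levi form of the plurisubharmonic function above, evaluated at the vector $(1,\alpha)$, is
\[
\mathcal L(\alpha)=F_{\zeta\bar\zeta}+2\re\alpha^*g+\alpha^*\mathsf N\alpha+\|\alpha\|_*^2\ge0.
\]
Expanding around $\alpha=p$ we obtain
\begin{equation}\label{eq:levi}
\mathcal L\big(\tfrac{p-q}2\big)\le\pi n\sigma^{(n)}+\re p^*vd(p+q)-\tfrac12\|p+q\|_*^2=\pi n\sigma^{(n)}-\tfrac12\big(\|q\|_*^2-\|p\|_*^2\big).
\end{equation}
Now $p=\mathcal Kq$, where $\mathcal K=d^{-1}\bS v$ is stochastic and self-adjoint for $\|\cdot\|_*$. The entries of $((1+\mathcal K)/2)^{2K}$ are $\gtrsim1/n$, and $e\mathcal Ke=-\mathcal K$. So $\pm1$ are simple eigenvalues with eigenvectors $1$ and $e$, at distance $\gtrsim1$ from the rest of the spectrum. Let $q_\perp$ be the part of $q$ orthogonal to $1$ and $e$. Then $\|q\|_*^2-\|p\|_*^2\gtrsim\|q_\perp\|_*^2$, and $(p-q)/2$ lies within distance $\|q_\perp\|_*$ of $\CC e$. The Levi form is positive semidefinite and vanishes on $(0,e)$. Hence \eqref{eq:levi} yields
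\[
n\lesssim\Tr P_MQ_M=\mathcal L(0)\le2\mathcal L\big(\tfrac{p-q}2\big)+4\|q_\perp\|_*^2\lesssim n\sigma^{(n)}.\qedhere
\]
\end{proof}

\section{Resolvent and singular value estimates}

In this section we assume \ref{A1}--\ref{A3} and $\zeta\in\mathbb B_\kappa$, and we put $Y=X+A-\zeta$. For $|\omega|\le c_*$ let
\[
G=(\bH(Y-\omega)-\ii\eta)^{-1},\qquad\ell(\omega,\eta)=\log|\det(\bH(Y-\omega)-\ii\eta)|,\qquad M=M(\zeta+\omega,\eta).
\]

\begin{proposition}[Local law]\label{pro:local}
Fix $\eps>0$ and put $\psi=(n\eta)^{-1/2}$. Uniformly for $n^{-1+\eps}\le\eta\le1$ and deterministic $B$ with $\|B\|\le1$, we have $G-M=O_\prec(\psi)$ and $\avg{B(G-M)}\prec\psi^2$.
\end{proposition}

\begin{proof}
Write $a=A-\zeta-\omega$ and $G_{xx}=\ii g_x$, where $g_x>0$. Let $\mathcal S[C]=\E\,\bH(X)C\bH(X)$ for deterministic $C$. Then $\mathcal S[G]=\ii\bS g+\mathcal T[G]$ with $\mathcal T[G]_{xy}=\E[\bH(X)_{xy}^2]\,G_{yx}$. Put $\widetilde{\mathcal E}(C)=1+(\ii\eta-\bH(a)+\mathcal S[C])C$, and let $\widetilde M$ be the zero of $\widetilde{\mathcal E}$ with positive imaginary part. By \cite[Theorem~1.5]{HKR}, if $n^{-1+\eps}\le\eta\lesssim1$, $\|\widetilde M\|\lesssim1$ and $G=O_\prec(\phi)$ for a deterministic $\phi\in[1,n^{\eps/20}]$, then
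\begin{equation}\label{eq:HKR}
\widetilde{\mathcal E}(G)=O_\prec(\phi^4\psi),\qquad\avg{B\widetilde{\mathcal E}(G)}\prec\phi^8\psi^2.
\end{equation}
By uniqueness $\widetilde M^*=-e\widetilde Me$. So $\widetilde M$ solves \eqref{eq:dyson} for a deformation $A'$ with $\|A'-A\|=\|\mathcal T[\widetilde M]\|\lesssim n^{-1/2}\|\widetilde M\|$. Proposition~\ref{pro:density}(i) and continuity in $\eta$ give $\|\widetilde M\|\lesssim1$.

We have $\mathbf x^*\mathcal T[G]G\mathbf y=n^{-1}\sum_y(G\mathbf x^{(y)})_y(G\mathbf y)_y$ with bounded deterministic vectors $\mathbf x^{(y)}$, and $|\avg{B\mathcal T[G]G}|\lesssim n^{-2}\|G\|_\HS^2$. Since $G^*G=\im G/\eta$, the bounds \eqref{eq:HKR} also hold for $\mathcal E=\widetilde{\mathcal E}(G)-\mathcal T[G]G$. With the diagonal matrix $h=\bS(g-v)$ we have
\begin{equation}\label{eq:GM}
G-M=\ii MhG-M\mathcal E.
\end{equation}
Put $\Lambda=\|g-v\|_\infty$. Note that $h=n^{-1}\sum_y(g-v)_yh^{(y)}$ with bounded deterministic diagonal matrices $h^{(y)}$. Thus $G-M=O_\prec(\phi\Lambda+\phi^4\psi)$. Inserting this in \eqref{eq:GM} gives $G-M=\ii MhM+O_\prec(\phi\Lambda^2+\phi^5\psi)$. The vector $y=e(g-v)$ has mean zero, because $\Tr eG=0$. Taking diagonal entries and using Lemma~\ref{lem:stab}, we get
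\begin{equation}\label{eq:Lambda}
\Lambda\lesssim\|r\|_\infty\prec\phi\Lambda^2+\phi^5\psi,\qquad r:=(1-\mathsf T\bS)y.
\end{equation}

If $\eta$ is a large constant, \eqref{eq:GM} gives $\Lambda\le\Lambda/2+O_\prec(\psi)$. For $\eta\sim1$ we can use $\|G\|\lesssim1$ above and get $\Lambda\le C\Lambda^2+O_\prec(\psi)$. By continuity $\Lambda\prec\psi$, and hence $G-M=O_\prec(\psi)$, at $\eta=1$. Suppose that the latter holds at some $\eta_1$. Since $\eta\im G$ increases with $\eta$, integrating $\partial_\eta G=\ii G^2$ shows that
\begin{equation}\label{eq:mono}
G=O_\prec(\eta_1/\eta)\qquad\text{for }\eta\le\eta_1.
\end{equation}
So \eqref{eq:Lambda} holds with $\phi=n^{\eps/20}$ for $\eta\ge\max\{\eta_1/\phi,n^{-1+\eps}\}$, simultaneously in $\eta$ by a grid argument. As $\phi^6\psi\le n^{-\eps/5}$, continuity gives $\Lambda\prec\phi^5\psi$ and therefore $G=O_\prec(1)$. Repeating the argument with $\phi=1$ gives $\Lambda\prec\psi$ and $G-M=O_\prec(\psi)$. After finitely many such steps the first claim follows.

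By \eqref{eq:HKR} and \eqref{eq:GM} we now have $\avg{br}\prec\psi^2$ for every deterministic $b$ with $\|b\|_\infty\lesssim1$. The vector $y'=y-r$ satisfies $(1-\mathsf T\bS)y'=\mathsf T\bS r$ and $\avg{y'}=-\avg r$. Hence $\|y'\|_\infty\prec\psi^2$ by Lemma~\ref{lem:stab}. Thus $\|h\|\prec\psi^2$, and \eqref{eq:GM} gives the second claim.
\end{proof}

We record three consequences. By \eqref{eq:mono}, simultaneously for $|\omega|\le c_*$ and $n^{-2}\le\eta\le1$,
\begin{equation}\label{eq:entries}
\max_{x,y}|G_{xy}|\prec1+(n\eta)^{-1}.
\end{equation}
We compare the derivatives of $\ell$ with \eqref{eq:dU} and integrate, first in $\omega$ at $\eta=1$ and then in $\eta$. In the same range this gives, with a random $\ell_0$ that does not depend on $(\omega,\eta)$,
\begin{equation}\label{eq:logdet}
\ell(\omega,\eta)=n\,\cU(\zeta+\omega,\eta)+\ell_0+O_\prec(1).
\end{equation}
Finally, with very high probability and for $n^{-1/2}\le\eta\le1$,
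\begin{equation}\label{eq:count}
\#\{j:\mathrm s_j(Y)\le\eta\}\gtrsim n\eta.
\end{equation}
Indeed, $\sum_jy/(\mathrm s_j^2+y^2)\sim n$ both for $y=\eta$ and for $y=\alpha\eta$ with a small constant $\alpha$. In the second sum the terms with $\mathrm s_j>\eta$ contribute only $O(\alpha n)$.

Let $\Pi_k$ be the coordinate projection onto $I_k$. The next lemma says that approximate null vectors have mass in every block. Related net arguments appear in \cite{Cook,BEYY}.

\begin{lemma}\label{lem:UP}
Assume also \ref{A4}. With very high probability, for all $k$ and all $x\in\CC^n$,
\begin{equation}\label{eq:UP}
\|Y\|\lesssim1,\qquad\|Yx\|+\|\Pi_kx\|\gtrsim\|x\|,\qquad\|Y^*x\|+\|\Pi_kx\|\gtrsim\|x\|.
\end{equation}
In case \textup{(R2)} we have in addition
\begin{equation}\label{eq:UPim}
\|Yx\|+\|\im\Pi_kx\|\gtrsim\|x\|.
\end{equation}
\end{lemma}

\begin{proof}
The norm bound is standard, and $Y^*$ satisfies the same assumptions as $Y$. We first reduce to Gaussian entries. Truncating the entries at $n^{-1/4}$ and recentering them changes $X$ and its covariances negligibly. Let $\mathcal Y$ be the real matrix of the map $x\mapsto(Yx,\Pi_kx)$, or of $x\mapsto(Yx,\im\Pi_kx)$. The claim says that the spectrum of $\left(\begin{smallmatrix}1&\mathcal Y\\\mathcal Y^T&0\end{smallmatrix}\right)$ has distance $\gtrsim1$ from zero. This is a deterministic matrix plus a sum of independent centered matrices of norm $O(n^{-1/4})$. The matrix variance of the sum is $O(1)$, and its bilinear forms in unit vectors have variance $O(1/n)$. By \cite[Theorem~2.6]{BvH}, with very high probability the spectrum is within Hausdorff distance $o(1)$ of that of the Gaussian matrix with the same mean and covariance.

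So let $X$ be Gaussian. In case (R1) it suffices to consider real $x$. In case (R2) we view $x$ as the real $n\times2$ matrix $(\re x,\im x)$, and otherwise as an $n\times1$ matrix. Let $x_k$ consist of the rows in $I_k$, and let $x_k'$ consist of the rows in $\bigcup_{l:z_{kl}=1}I_l$. Choose constants $1/(2K)=\eps_0>\eps_1>\dots>\eps_{4K+1}=\eps_*$, each sufficiently small in terms of the previous one. For every unit $x$ there is $j\le4K$ such that no singular value of any $x_k$ or $x'_k$ lies in $(\eps_{j+1},\eps_j]$. Let $r_k\le r_k'$ count their singular values above $\eps_j$.

Fix $j$, $(r_k)$ and $(r_k')$ with $r_k<r_k'$ for some $k$. Put $b=2$ in case (C) and $b=1$ otherwise. The corresponding set of $x$ contains a $C\eps_{j+1}$-net with at most $(C/\eps_{j+1})^{K+b\sum|I_k|r_k}$ points. For each of these points the coordinates $(Yx)_i$ are independent Gaussians, and for $i\in I_k$ they have variance $\gtrsim\eps_j^2/n$ in $br_k'$ real directions. Hence $\PP(\|Yx\|\le C'\eps_{j+1})\le(C''\eps_{j+1}/\eps_j)^{b\sum|I_k|r_k'}$. The second exponent exceeds the first by at least $cn-K$. By a union bound, with very high probability $\|Yx\|>\eps_{j+1}$ for all these $x$.

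Now suppose $\|x\|=1$ and $\|Yx\|\le\eps_*$. Then $r_k=r_k'$ for all $k$, so $r_l\le r_k$ whenever $z_{kl}=1$. Thus all $r_k$ are equal, and they are positive. In the cases (C) and (R1) this proves the claim. In case (R2) suppose that $\|\im x_{k_0}\|\le\eps_*$ for some $k_0$. Then all $r_k$ and $r_k'$ equal one. So there are unit vectors $f_k\in\R^2$ with $\|x_k'f_k\|\le\eps_{j+1}$ and $\|x_kf_k^\perp\|\ge\eps_j/2$. Expanding $(0,1)^T$ in the basis $f_k,f_k^\perp$ gives $\|\im x_l\|\lesssim(\|\im x_k\|+\eps_{j+1})/\eps_j$ for $z_{kl}=1$. Hence $\|\im x\|\le(C/\eps_j)^K\eps_{j+1}$. But then $\|\im(Yx)\|\ge|\im\zeta|/2$, a contradiction.
\end{proof}

The following lemma uses the distance argument of \cite{RV}.

\begin{lemma}[Smallest singular value]\label{lem:smin}
Suppose that \eqref{eq:UP} holds with very high probability. For fixed $\eps\in(0,1/4)$ and $|\omega|\le n^{-1/5}$ we have $\PP(\mathrm s_1(Y-\omega)\le n^{-1-\eps})\le n^{-\eps/2}$.
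\end{lemma}

\begin{proof}
We write $Y$ for $Y-\omega$, which also satisfies \eqref{eq:UP}. Fix $i\in I_k$. Let $\nu$ be a unit vector that is annihilated by all rows other than the $i$-th and depends only on these rows. Put $\Delta_i=(Y\nu)_i$, so that $\|Y\nu\|=|\Delta_i|$. Then $(0,\nu)=\Delta_iG_{\cdot\,i}-\ii\eta G(0,\nu)$. We use this with $\eta=1/n$. By \eqref{eq:entries}, $GG^*=\im G/\eta$ and \eqref{eq:UP}, with very high probability $|\Delta_i|\le n^{-1/2}$ implies $\|\nu\|_\infty\le n^{-1/4}$ and $\|\Pi_k\nu\|\gtrsim1$. These two properties do not involve row $i$. Given them, the real or the imaginary part of $\Delta_i$ has variance $\gtrsim1/n$. The Berry--Esseen theorem yields $\PP(|\Delta_i|\le2n^{-1/2-\eps})\lesssim n^{-\eps}$.

If $\mathrm s_1\le n^{-1-\eps}$, then the associated left singular vector $u$ satisfies $|u_i\Delta_i|\le n^{-1-\eps}$ for all $i$, and $\|u\|_\infty\prec n^{-1/2}$ by \eqref{eq:entries}. So at least $n^{1-\eps/4}$ indices have $|u_i|\ge\frac12n^{-1/2}$, and hence $|\Delta_i|\le2n^{-1/2-\eps}$. Markov's inequality completes the proof.
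\end{proof}

\section{Proof of main results -- Theorem~\ref{thm:main} and Corollary~\ref{cor:AK}}\label{sec:proof}

We first state two results on matrices with a Gaussian component in one block. Their proofs are given in Section~\ref{sec:block}. After relabelling, $I_1=\{1,\dots,m\}$. Put $\Pi=\Pi_1$ and $\bP=\Pi\oplus\Pi$. Let $B_s^\beta$ be an $m\times m$ matrix of independent real ($\beta=1$) or complex ($\beta=2$) Brownian motions with $\E|(B^\beta_s)_{ij}|^2=s/m$. We place it in the upper left corner of an $n\times n$ matrix. Let $t=n^{-\delta}$ with a fixed $\delta>0$.

\begin{definition}
A matrix $Y_0\in\CC^{n\times n}$ is \emph{$t$-regular} if it satisfies \eqref{eq:UP} for $k=1$, its lower right block of size $n-m$ is invertible, and it has $\gtrsim t^2n$ singular values of size $O(t^2)$.
\end{definition}

\begin{proposition}[One Gaussian block]\label{pro:block}
There is a universal $\delta_0\in(0,1/20)$ with the following property. Let $\delta\le\delta_0$, let $Y_0$ be deterministic and $t$-regular, and let $Y=Y_0+B_t^\beta$. Then there is $\theta=\theta(Y_0,t)\ge0$ such that:
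\begin{enumerate}[label=(\roman*)]
\item Let $r=n^{-1/5}$ and let $\varphi$ be a fixed smooth function, supported in the unit disc, with $\int\varphi=1$. With very high probability
\[
\frac1{4nr^2}\int\Delta\varphi(w)\,\ell(rw,n^{-1/2})\,\dd^2w=\theta+o(1).
\]
\item Suppose that $\theta\gtrsim1$, and that $Y_0$ is real if $\beta=1$. Then $\sum_{\xi\in\spec Y}\delta_{\sqrt{n\theta}\,\xi}\to\Gin_\beta$ in distribution.
\end{enumerate}
\end{proposition}

We also regularize on the first block alone. Define
\[
\cG(\omega,\eta)=(\bH(Y-\omega)-\ii\eta\bP)^{-1},\qquad\ell^\Pi(\omega,\eta)=-\log|\det\cG(\omega,\eta)|,\qquad R(\omega,\eta)=(\cG_{i,n+j})_{i,j\le m}.
\]
For all but finitely many $\omega$ these are well defined and $\|R\|\le1/\eta$, see \eqref{eq:schur}.

\begin{proposition}[Real noise at non-real points]\label{pro:conj}
Fix $\eps\in(0,1/10)$ and let $\delta$ be small enough in terms of $\eps$. Let $Y_0$ be deterministic and $t$-regular and satisfy \eqref{eq:UPim} for $k=1$. Let $Y=Y_0+B^1_t$ and $\eta=n^{-1-\eps}$. Then, uniformly for $|\omega|,|\omega'|\le n^{-1/5}$ outside a finite set, $|\Tr R(\omega,\eta)R(\omega',\eta)^T|\le n^{1+5\eps}$ with very high probability.
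\end{proposition}

Fix a real $\varphi\in C_c^\infty(\CC)$ and put
\[
\mathcal N_\eta=\frac1{4\pi}\int\Delta\varphi(w)\,\ell(w/\sqrt n,\eta)\,\dd^2w.
\]
Define $\mathcal N^\Pi_\eta$ in the same way from $\ell^\Pi$. Girko's formula reads $\mathcal N_0=\sum_{\xi\in\spec Y}\varphi(\sqrt n\,\xi)$.

\begin{lemma}[Regularization]\label{lem:reg}
Let $Y$ and $\eps$ be as in Lemma~\ref{lem:smin} and let $\eta=n^{-1-\eps}$. Then $\mathcal N_\eta-\mathcal N_0$ and $\mathcal N_\eta^\Pi-\mathcal N_0$ tend to zero in probability.
\end{lemma}

\begin{proof}
By \eqref{eq:F} we have $\ell(\omega,0)\le\ell^\Pi(\omega,\eta)\le\ell(\omega,\eta)$. It therefore suffices to show that
\[
D(w)=\ell(w/\sqrt n,\eta)-\ell(w/\sqrt n,0)=\sum_j\log(1+\eta^2/\mathrm s_j^2)
\]
tends to zero in $L^1(\mathbb D)$ in probability, for every disc $\mathbb D$ centered at zero. On the event $\mathrm s_1\ge y:=n^{-1-\eps/2}$ we have $D\le2n^{-\eps}\sum_jy^2/(\mathrm s_j^2+y^2)\prec n^{-\eps}$ by \eqref{eq:entries}. Hence $\PP(D(w)>n^{-\eps/2})\lesssim n^{-\eps/4}$ by Lemma~\ref{lem:smin}. With probability $1-o(1)$, therefore, $D(0)\le1$ and the set $\{w\in\mathbb D:D(w)>n^{-\eps/2}\}$ has area at most $n^{-\eps/5}$.

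By \eqref{eq:logdet} and Proposition~\ref{pro:density}(ii), with very high probability there is an affine function $h$ with $-n^{\eps/20}\le\ell(w/\sqrt n,\eta)-h(w)\le0$ on $2\mathbb D$. Then $u(w)=\ell(w/\sqrt n,0)-h(w)$ is subharmonic and nonpositive on $2\mathbb D$. The Riesz representation gives $\|u\|_{L^2(\mathbb D)}\lesssim|u(0)|\lesssim n^{\eps/20}$. Thus $\|D\|_{L^2(\mathbb D)}\lesssim n^{\eps/20}$, and the Cauchy--Schwarz inequality yields $\|D\|_{L^1(\mathbb D)}\lesssim n^{-\eps/20}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to subsequences, we may assume that $\sigma^{(n)}(\zeta)$ converges. It then suffices to identify the limit of $\E\exp(\ii\mathcal N_0)$ for every $\varphi$. Let $t=n^{-\delta}$, where $\delta\le\delta_0/2$ is so small that Proposition~\ref{pro:conj} holds with $\eps=\delta_0/10$.

\emph{Step 1: Creating a Gaussian block.} Let $\vartheta=Ct$ with a large constant $C$. Let $\alpha_{ij}$ take the values $0,1,2$ with probabilities $7\vartheta/4$, $1-2\vartheta$, $\vartheta/4$. Let $g_{ij}$ be centered Gaussian with the same real covariance matrix as $x_{ij}$. All these variables are independent. Put $\tilde x_{ij}=\alpha_{ij}x_{ij}+\sqrt\vartheta\,g_{ij}$. Since $\E\alpha_{ij}^2=1-\vartheta$ and $\E\alpha_{ij}^3=1$, all mixed moments of $\tilde x_{ij}$ and $x_{ij}$ up to order three agree. Those of order four differ by $O(t/n^2)$.

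Take $\eps=\delta/10$ and $\eta=n^{-1-\eps}$, and replace the $x_{ij}$ by the $\tilde x_{ij}$ one at a time. Every intermediate matrix satisfies \ref{A1} and has profile $S$. By \eqref{eq:entries} its resolvent entries are $O_\prec(n^\eps)$. By the resolvent identity this persists when one entry of $X$ changes by at most $n^{-1/4}$. The $k$-th derivatives of $\ell$ with respect to an entry are polynomials of degree $k$ in the resolvent entries. On exceptional events we use $\|G\|\le1/\eta$. Taylor expansion with a fifth order remainder shows that $\E\exp(\ii\mathcal N_\eta)$ changes in total by $O_\prec(tn^{4\eps}+n^{-1/2+5\eps})=o(1)$. By Lemmas~\ref{lem:UP} and~\ref{lem:reg} we may therefore replace $X$ by $\widetilde X$.

In distribution, $\widetilde X=X'+B^2_{2t}$ in case (C) and $\widetilde X=X'+B^1_{2t}$ otherwise. Here $X'$ is independent of the Brownian motion and satisfies \ref{A1}, \ref{A2} and \ref{A4}. Put $Y'=X'+A-\zeta$. Consider any independent sum $Y'+B^1_s+B^2_{s'}$ with $s+s'\le2t$. With very high probability the Brownian terms have norm $o(1)$, so the sum inherits \eqref{eq:UP}, and in case (R2) also \eqref{eq:UPim}, from $Y'$. Its variances differ from $s_{ij}$ by $O(t/n)$, so it satisfies \eqref{eq:count} by Proposition~\ref{pro:density}(i). Its lower right block is almost surely invertible, since the diagonal entries have Gaussian components. Hence, with very high probability, it is both $t$-regular and $t'$-regular, where $t'=n^{-\delta_0}$.

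\emph{Step 2: Making the block complex in case \textup{(R2)}.} Now take $\eps=\delta_0/10$ and $\eta=n^{-1-\eps}$. For $0\le s\le t'$ consider $Y^{(s)}=Y'+B^1_{2t-s}+B^2_s$, which has profile $S$. Let $\partial_{ij}$ be the complex derivative with respect to the entry $(i,j)$. Then
\[
\frac{\dd}{\dd s}\E\exp(\ii\mathcal N^\Pi_\eta)=-\frac1{2m}\sum_{i,j\le m}\E\,(\partial_{ij}^2+\bar\partial_{ij}^2)\exp(\ii\mathcal N_\eta^\Pi).
\]
We have $\bar\partial_{ij}\ell^\Pi=R_{ij}$ and $\bar\partial_{ij}^2\ell^\Pi=-R_{ij}^2$. So the right-hand side is bounded by a constant times the essential supremum of $m^{-1}\E|\Tr R(\omega,\eta)R(\omega',\eta)^T|$ over $\omega,\omega'=O(n^{-1/2})$, plus the same expression with $\omega'=\omega$. We condition on everything except an independent summand $B^1_t$ and apply Proposition~\ref{pro:conj}. The derivative is $O(n^{5\eps})$, and $t'n^{5\eps}\to0$. By Lemma~\ref{lem:reg} we may replace $Y^{(0)}$ by $Y^{(t')}$.

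\emph{Step 3: Conclusion.} In case (R2) rename $t'$ as $t$. In all cases we have arrived at a matrix $Y_0+B^\beta_t$ with profile $S$, where $\beta$ is as in the theorem. The matrix $Y_0$ is independent of $B^\beta_t$, is $t$-regular with very high probability, and is real if $\beta=1$. By \eqref{eq:logdet} and Proposition~\ref{pro:density}(ii), the left-hand side in Proposition~\ref{pro:block}(i) equals $\pi\sigma^{(n)}(\zeta)+o(1)$ with very high probability. Thus $\theta(Y_0,t)-\pi\sigma^{(n)}(\zeta)\to0$ in probability. As $\sigma^{(n)}(\zeta)\sim1$, the theorem follows from Proposition~\ref{pro:block}(ii), applied conditionally on $Y_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AK}]
For fixed $\eta>0$ the average $\avg{v(\zeta,\eta)}$ converges to its counterpart for the limiting equation \cite[Lemma~5.1]{AK}. For some $\kappa>0$ the latter exceeds $2\kappa$ for all small $\eta$. Choosing $\eta$ small and using the bound on $\dot v$ from the proof of Proposition~\ref{pro:density}, we get $\zeta\in\mathbb B_\kappa$ for large $n$. The densities $\sigma^{(n)}$ are uniformly Lipschitz near $\zeta$, and $\sigma^{(n)}\to\sigma$ weakly \cite[Corollary~3.7]{AK}. Hence $\sigma^{(n)}(\zeta)\to\sigma(\zeta)$.
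\end{proof}

\section{Matrices with one Gaussian block}\label{sec:block}

It remains to prove Propositions~\ref{pro:block} and~\ref{pro:conj}. In expressions $t^{\pm C}$ the exponent $C$ may change from line to line. It depends at most on $\eps$, and $\delta$ is chosen small afterwards.

\subsection{Reduction to the block}

Split $Y_0$ into blocks $Y_{11},Y_{12},Y_{21},Y_{22}$, where $Y_{11}$ is $m\times m$, and put
\[
W_s=Y_{11}-Y_{12}Y_{22}^{-1}Y_{21}+B^\beta_s,\qquad\Phi^*=\begin{pmatrix}1&-Y_{12}Y_{22}^{-1}\end{pmatrix},\qquad\Psi=\begin{pmatrix}1\\-Y_{22}^{-1}Y_{21}\end{pmatrix}.
\]
We have no useful bounds on the norms of $W_0$, $\Phi$ and $\Psi$. For $W=W_s$ and $\eta>0$ define
\[
P=\eta(WW^*+\eta^2)^{-1},\qquad Q=\eta(W^*W+\eta^2)^{-1},\qquad R=W(W^*W+\eta^2)^{-1}.
\]
By the Schur complement formula, the $n\times n$ blocks of $\cG=\cG(0,\eta)$ for $Y=Y_0+B^\beta_s$ are
\begin{equation}\label{eq:schur}
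\cG_{11}=\ii\Phi P\Phi^*,\qquad\cG_{22}=\ii\Psi Q\Psi^*,\qquad\cG_{21}=\cG_{12}^*=\Psi R^*\Phi^*+(0\oplus Y_{22}^{-1}).
\end{equation}
Let $W=U\lambda V^*$ be a singular value decomposition with $\lambda_1\le\dots\le\lambda_m$. If $W$ is invertible, comparing $\eta=0$ with $\eta=1$ gives
\begin{equation}\label{eq:inverse}
Y^{-1}=\cG_{21}(0,1)+\Psi V\lambda^{-1}(1+\lambda^2)^{-1}U^*\Phi^*.
\end{equation}

With very high probability $\|B_t^\beta\|\le1$, and then $Y_0+B_t^\beta$ also satisfies \eqref{eq:UP} for $k=1$. For every $Y$ with this property,
\begin{equation}\label{eq:Gbound}
\|(\bH(Y)-\ii\eta D)^{-1}\|\lesssim1/\eta\qquad\text{for diagonal $D$ with $\bP\le D\le1$ and $0<\eta\le2$.}
\end{equation}
Indeed, if $\|x\|=1$ and $f=(\bH(Y)-\ii\eta D)x$, then $\|\bP x\|^2\le\|Dx\|^2\le\|f\|/\eta$. So \eqref{eq:UP} gives $1\lesssim\|f\|+(\|f\|/\eta)^{1/2}$. From \eqref{eq:schur}--\eqref{eq:Gbound} we get $\mathrm s_j(Y)^{-1}\lesssim1+\lambda_j^{-1}$. Using continuity in $Y_{11}$ if $W_0$ is singular, we conclude that
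\begin{equation}\label{eq:W0}
W_0\text{ has $\gtrsim t^2n$ singular values of size $O(t^2)$.}
\end{equation}

\subsection{Estimates along characteristics}

In this subsection $W_0$ may be complex also when $\beta=1$. For a deterministic $m\times m$ matrix $J$ put
\[
u=\avg P,\quad\gamma=\partial_\eta u=\avg{RR^*-P^2},\quad\chi=\avg{R^*PJ},\quad T=P^{1/2}JQ^{1/2},\quad\tau_k=\avg{|T|^k}.
\]
We write $u_0$, $\gamma_0$, $\chi_0$ for the values at $W_0$. The function $u_0(y)/y$ is decreasing. By \eqref{eq:W0} it equals $1/t$ at a unique point $\eta_*$, and $t^{3/2}\lesssim\eta_*\le1$. Note that $|\gamma_0|\le u_0/y$ and $\gamma_0=u_0/y-2\avg{P^2}\le u_0/y-2u_0^2$. Hence, for $y\in[\eta_*,2]$ and $0\le s\le t$,
\begin{equation}\label{eq:init}
t^C\le u_0(y)\le2/t,\qquad t^C\le1-s\gamma_0(y)\le2.
\end{equation}
So for each $\eta\in[0,1]$ there is a unique $\eta_0\in[\eta_*,2]$ with $\eta_0-tu_0(\eta_0)=\eta$. We put $\rho=u_0(\eta_0)$ and $\eta_s=\eta_0-s\rho$, and we evaluate all quantities at time $s$ at $(W_s,\eta_s)$. With $\rho_*=u_0(\eta_*)$ we have $|\rho-\rho_*|\le t^{-C}\eta$. Define
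\[
\gamma^\circ_s=\frac{\gamma_0}{1-s\gamma_0},\qquad\chi_s^\circ=\frac{\chi_0}{1-s\gamma_0},\qquad\tau^\circ_s=\tau_2\big|_{s=0}+\frac{2s|\chi_0|^2}{1-s\gamma_0}.
\]

\begin{lemma}\label{lem:flow}
Fix $\eps\in(0,1/10)$ and let $\delta$ be small enough. Let $n^{-1+\eps}\le\eta\le1$, and suppose that $\|T\|\le t^{-2}$ at time zero. With very high probability, for all $s\le t$,
\[
|u-\rho|\le\frac{t^{-C}}{n\eta_s},\qquad|\tau_2-\tau_s^\circ|\le\frac{t^{-C}}{\sqrt{n\eta_s}},\qquad\|T\|^2\le\frac{n^\eps}{\eta_s}.
\]
\end{lemma}

\begin{proof}
It\^o's formula for $(\bH(W_s)-\ii\eta_s)^{-1}=\left(\begin{smallmatrix}\ii P&R\\R^*&\ii Q\end{smallmatrix}\right)$ gives
\begin{equation}\label{eq:ito}
\begin{gathered}
\dd P=-P\,\dd B\,R^*-R\,\dd B^*P+\mathcal DP\,\dd s,\qquad
\dd Q=-R^*\dd B\,Q-Q\,\dd B^*R+\mathcal DQ\,\dd s,\\
\dd R=P\,\dd B\,Q-R\,\dd B^*R+\mathcal DR\,\dd s,\qquad
\mathcal D:=(u-\rho)\partial_\eta-\tfrac{2-\beta}m\nabla_{\bar R}.
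\end{gathered}
\end{equation}
Here $\nabla_{\bar R}$ is the derivative in $W$ in the direction $\bar R$. Let $f$ be the normalized trace of a product of these matrices and of constant ones. Then $\dd f$ is the sum of a martingale term with quadratic variation $O(|\nabla f|^2/n)\,\dd s$, the term $\mathcal Df\,\dd s$, and the cross variations of pairs of factors. The latter are computed from
\begin{equation}\label{eq:contr}
\avg{\dd B\,C_1\,\dd B^*C_2}=\avg{C_1}\avg{C_2}\,\dd s,\qquad\avg{\dd B\,C_1\,\dd B\,C_2}=\tfrac{2-\beta}m\avg{C_1^TC_2}\,\dd s.
\end{equation}
We call terms of the first kind \emph{main terms}, and terms of the second kind and their conjugates \emph{transposed terms}. Using $QR^*=R^*P$, we find that the main terms of $u$, $\gamma$, $\chi$ and $\tau_2=\avg{PJQJ^*}$ add up to
\[
0,\qquad\gamma^2,\qquad\gamma\chi,\qquad2|\chi|^2,
\]
respectively. The last three describe the differential equations solved by $\gamma^\circ$, $\chi^\circ$ and $\tau^\circ$.

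To bound the other terms we write $\eta$ for $\eta_s$. We have $P^2+RR^*=P/\eta$ and $Q^2+R^*R=Q/\eta$. So $P^{1/2}$, $Q^{1/2}$, $R^*P^{-1/2}$ and $Q^{-1/2}R^*$ all have norm at most $\eta^{-1/2}$. In every term produced by \eqref{eq:ito}, each $J$ has $P$ or $R^*$ on its left and $Q$ or $R^*$ on its right. It can therefore be absorbed into a factor $T$, and likewise $J^*$ into $T^*$. The logarithmic $\eta$-derivatives of the singular values of $P$, $Q$ and $R$ are $O(1/\eta)$. As long as $u\le2\rho$, H\"older's inequality for Schatten norms gives the following bounds, up to factors $t^{-C}$:
\[
\begin{array}{c|ccc}
f&|\nabla f|&|\partial_\eta f|&\text{transposed terms}\\\hline
u&n^{-1/2}\eta^{-3/2}&|\gamma|&0\\
\gamma&n^{-1/2}\eta^{-5/2}&\eta^{-2}&n^{-1}\eta^{-3}\\
\chi&n^{-1/2}\eta^{-2}\sqrt{\tau_2}&\eta^{-3/2}\sqrt{\tau_2}&n^{-1}\eta^{-5/2}\sqrt{\tau_2}\\
\tau_{2p}&\eta^{-1}\tau_{2p}&\eta^{-1}\tau_{2p}&n^{-1}\eta^{-2}\tau_{2p}
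\end{array}
\]
Moreover, $m^{-1}|\nabla_{\bar R}f|\le t^{-C}(n\eta)^{-1/2}|\nabla f|$, and $\int_0^s\eta_r^{-k}\dd r\le t^{-C}\eta_s^{1-k}$ for $k\ge1$. A continuous martingale with quadratic variation at most $b^2\eta_s^{-2k}$ is bounded by $t^{-1}b\,\eta_s^{-k}$ for all $s$, with very high probability. This follows from the exponential martingale inequality on dyadic ranges of $\eta_s$. We now estimate the four quantities in turn.

First stop the process when $u=2\rho$ or $|\gamma-\gamma^\circ|=\eta_s^{-1}(n\eta_s)^{-1/2}$. Up to this time $\int(|\gamma|+|\gamma^\circ|)\le C|\log t|$ by \eqref{eq:init}. The differences $u-\rho$ and $\gamma-\gamma^\circ$ satisfy linear equations with coefficients $\gamma$ and $\gamma+\gamma^\circ$. Gronwall's lemma and the table give, in this order,
\begin{equation}\label{eq:ugamma}
|u-\rho|\le t^{-C}(n\eta_s)^{-1},\qquad|\gamma-\gamma^\circ|\le t^{-C}n^{-1}\eta_s^{-2}.
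\end{equation}
Since $n\eta_s\ge n^\eps$, with very high probability the process is not stopped.

Next stop when $\tau_2=\tau_t^\circ+1$, which is at most $t^{-C}$. Up to this time Gronwall's lemma gives $|\chi-\chi^\circ|\le t^{-C}n^{-1}\eta_s^{-3/2}$. Integrating the equation for $\tau_2$ then gives $|\tau_2-\tau^\circ_s|\le t^{-C}(n\eta_s)^{-1/2}$. Again the process is not stopped. In particular $|\chi|\le t^{-C}\eta_s^{-1/2}$.

Finally we prove by induction on $p$ that
\begin{equation}\label{eq:tauk}
\tau_k\le t^{-C}\eta_s^{1-k/2}\qquad(2\le k\le2p).
\end{equation}
A main term of $\tau_{2p}=\avg{(PJQJ^*)^p}$ is a product of two traces, which contain $k$ and $2p-k$ factors $J$ or $J^*$, where $1\le k\le2p-1$. A trace with $k\ge2$ such factors is bounded by $\tau_k/\eta_s$. A trace with one factor equals $\chi$ or $\bar\chi$. Let $p\ge2$ and stop when $\eta_s^{p-1}\tau_{2p}=L$, where $L=t^{-C'}$. By the induction hypothesis and $\tau_{2p-1}^2\le\tau_{2p-2}\tau_{2p}$, the main terms are bounded by $t^{-C}\sqrt L\,\eta_s^{-p}$. Hence $\eta_s^{p-1}\tau_{2p}\le t^{-C}(\sqrt L+Ln^{-\eps/2})$, with $C$ independent of $C'$. For large $C'$ and small $\delta$ this is less than $L$, which proves \eqref{eq:tauk}. The last claim follows from $\|T\|^{2p}\le m\tau_{2p}$ with $p>2/\eps$.
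\end{proof}

The lemma applies to $J=\Phi^*\Psi$, since then $\|T\|\le\|\cG\|\lesssim1/\eta_*$ at time zero by \eqref{eq:schur} and \eqref{eq:Gbound}. It also applies to $J=W_0$, for which $\|T\|\le1/2$ at time zero. From now on $J=\Phi^*\Psi$ unless stated otherwise.

\begin{proof}[Proof of Proposition~\ref{pro:block}(i)]
For all but finitely many $|\omega|\le n^{-1/5}$ the matrix $Y_0-\omega$ is $t$-regular, so the above applies to it. By \eqref{eq:schur},
\[
m\tau_2=-\Tr\cG_{11}\cG_{22}=\partial_\omega\partial_{\bar\omega}\ell^\Pi,\qquad2m\chi=-\partial_\eta\Tr\cG_{21},\qquad2mu=\im\Tr\bP\cG.
\]
At time zero $\|\cG\|\le t^{-C}$. So $u_0$, $\gamma_0$, $\chi_0$ and $\tau_2|_{s=0}$ are Lipschitz in $(\omega,\eta_0)$ with constant $t^{-C}$. By \eqref{eq:init}, $m\tau_t^\circ/n$ is Lipschitz in $(\omega,\eta)$ with constant $t^{-C}$. We define $\theta$ as its value at $(0,0)$. Lemma~\ref{lem:flow} with $\eps=10^{-3}$ shows that at time $t$, with very high probability,
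\begin{equation}\label{eq:theta}
|m\tau_2/n-\theta|\le t^{-C}\big(|\omega|+\eta+(n\eta)^{-1/2}\big).
\end{equation}

To pass from $\ell^\Pi$ to $\ell$, put $G_y=(\bH(Y-\omega)-\ii\eta\bP-\ii y(1-\bP))^{-1}$ for $0\le y\le\eta$. The resolvent identity and \eqref{eq:Gbound} give $\|G_y\|_\HS\lesssim\|\cG\|_\HS$. Applying \eqref{eq:UP} to the columns and then to the rows of $\cG$ gives $\|\cG\|_\HS^2\lesssim n+\|\bP\cG\bP\|_\HS^2=n+2mu/\eta$. Hence
\[
0\le\ell-\ell^\Pi=\int_0^\eta\im\Tr(1-\bP)G_y\,\dd y\le\eta^2\sup_y\|G_y\|_\HS^2\le t^{-C}n\eta.
\]
For $\eta=n^{-1/2}$ this is $o(nr^2)$. When $\|B^\beta_t\|\le1$, both $\tau_2$ and $\ell-\ell^\Pi$ are bounded by a power of $n$ for all $\omega$. So by Fubini's theorem the exceptional $\omega$ can be neglected in the integral, and the claim follows from \eqref{eq:theta} by integration by parts.
\end{proof}

\subsection{Resampling -- proof of Proposition~\ref{pro:block}(ii)}

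We work at time $t$ and take $\eps=10^{-3}$. Put
\[
N=\lfloor n^{1/10}\rfloor,\qquad\eta_N=\frac N{m\rho_*},\qquad\mu_j=m\rho_*\lambda_j,\qquad p_j(\eta)=\frac\eta{\lambda_j^2+\eta^2}.
\]
Let $\Omega$ be the event that $\|B^\beta_t\|\le1$ and that the estimates of Lemma~\ref{lem:flow} hold at time $t$, for both choices of $J$ and all $\eta\in[n^{-1+\eps},1]$, up to a factor two. By a grid argument $\Omega$ has very high probability.

The matrix $W=W_t$ is real if $\beta=1$. We realize it as $U\lambda V^*$, where $(U,\lambda,V)$ has density proportional to
\begin{equation}\label{eq:svd}
\exp\Big(-\frac{\beta m}{2t}\|U\lambda V^*-W_0\|_\HS^2\Big)\prod_{i<j}(\lambda_j^2-\lambda_i^2)^\beta\prod_i\lambda_i^{\beta-1}
\end{equation}
with respect to the Haar measures on the orthogonal or unitary group and the Lebesgue measure on $\{0<\lambda_1<\dots<\lambda_m\}$. Let $U_N$ and $V_N$ be the first $N$ columns of $U$ and $V$. Take $N\times N$ Haar matrices $O_1,O_2$, independent of each other and of $(U,\lambda,V)$, and write $U_N=\mathsf UO_1$ and $V_N=\mathsf VO_2$. Let $\mathcal F$ be the $\sigma$-algebra generated by $\mathsf U$, $\mathsf V$, the remaining columns of $U$ and $V$, and $(\lambda_j)_{j>N}$.

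\emph{Step 1: The conditional law.} On $\Omega$ we have $\sum_iy/(\mu_i^2+y^2)=1+o(1)$ uniformly for $\sqrt N\le y\le N^5$. Take any sequence $j=j_n\in[N,N^4]$. By the continuity theorem for Stieltjes transforms, $j^{-1}\sum_i\delta_{\mu_i/j}$ converges vaguely to $\frac2\pi\dd x$ on $[0,\infty)$. Hence, on $\Omega$,
\begin{equation}\label{eq:rigid}
\mu_j=(1+o(1))\frac{\pi j}2\quad\text{uniformly for }N<j\le N^4,\qquad\sum_{j>N^4}\mu_j^{-2}\lesssim N^{-4}.
\end{equation}
In particular $p_j(\eta_N)\sim1/\eta_N$ for $j\le N$. The bound on $\|T\|$ for $J=W_0$ gives
\begin{equation}\label{eq:tilt}
\|\mathsf U^*W_0\mathsf V\|\le n^\eps\sqrt{N/n}.
\end{equation}
Both \eqref{eq:rigid} and \eqref{eq:tilt} are $\mathcal F$-measurable statements. When they hold, the part of the exponent in \eqref{eq:svd} that is not $\mathcal F$-measurable is bounded by a constant times
\[
\frac mtN\lambda_{N+1}\big(\lambda_{N+1}+\|\mathsf U^*W_0\mathsf V\|\big)\le t^{-C}n^\eps N^{5/2}n^{-1/2}=o(1).
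\]
Also $\prod_{i\le N}\prod_{j>N^4}(1-\mu_i^2/\mu_j^2)=1-O(1/N)$. Given $\mathcal F$, the law of $(O_1,O_2,(\mu_i)_{i\le N})$ therefore has density $1+o(1)$, uniformly, with respect to
\[
\mathbb Q=\mathrm{Haar}\otimes\mathrm{Haar}\otimes\pi_y,\qquad y=(\mu_j)_{N<j\le N^4}.
\]
Here $\pi_y$ is the probability measure on $\{0<x_1<\dots<x_N<y_{N+1}\}$ with density proportional to
\[
\prod_{i<j\le N}(x_j^2-x_i^2)^\beta\prod_{i\le N}x_i^{\beta-1}\prod_{i\le N<j\le N^4}(y_j^2-x_i^2)^\beta.
\]

\emph{Step 2: The small singular values.} The function $\log(b^2-a^2)$ has a positive mixed derivative on $\{0<a<b\}$. So for $y\le y'$ the densities satisfy $\pi_y(x\wedge x')\pi_{y'}(x\vee x')\ge\pi_y(x)\pi_{y'}(x')$. By the Holley--Preston theorem \cite{Pre}, this implies that $\pi_{y'}$ stochastically dominates $\pi_y$. Moreover, $\pi_{\alpha y}$ is the dilation of $\pi_y$ by $\alpha$. By \eqref{eq:rigid}, $\pi_y$ thus lies stochastically between two dilations, by factors $1\pm o(1)$, of the measure with $y_j=\pi j/2$.

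All of this applies to $m=n$ and $Y_0=0$. In that case $\rho_*=t^{-1/2}$, and the $\mu_j/n$ are the singular values of a Gaussian matrix with i.i.d.\ entries of variance $1/n$. For this matrix, $(\mu_j)_{j\le l}$ converges in distribution to the hard edge process $(\mu_j^\infty)_{j\le l}$ for each $l$ \cite{RR}, and $\PP(\mu_j\le\alpha j)\le(C\alpha)^j$ \cite{Sza,CD}. The stochastic comparison transfers these facts to general $Y_0$. Under \eqref{eq:rigid},
\begin{equation}\label{eq:hard}
(\mu_j)_{j\le l}\to(\mu^\infty_j)_{j\le l}\text{ under }\mathbb Q,\qquad\lim_{\alpha\downarrow0}\limsup_{n\to\infty}\mathbb Q\Big(\min_{j\le N}\mu_j/j<\alpha\Big)=0.
\end{equation}

\emph{Step 3: The characteristic polynomial.} The matrix
\[
\mathcal R=Y^{-1}-\Psi V_N\,\mathrm{diag}(\lambda_j^{-1})_{j\le N}\,U_N^*\Phi^*
\]
is $\mathcal F$-measurable by \eqref{eq:schur} at $\eta=0$. Put $\omega=w/\sqrt{n\theta}$ and $\mu=(\mu_j)_{j\le N}$. If $1-\omega\mathcal R$ is invertible, then $\det(Y-\omega)=\det Y\det(1-\omega\mathcal R)f_n(w)$, where
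\[
f_n(w)=\det\big(1-w\mu^{-1}O_1^*E(w)O_2\big),\qquad E(w)=\frac{m\rho_*}{\sqrt{n\theta}}\,\mathsf U^*\Phi^*(1-\omega\mathcal R)^{-1}\Psi\mathsf V.
\]
We claim that on $\Omega$, for all $|w|\le n^\eps$,
\begin{equation}\label{eq:E}
1-\omega\mathcal R\text{ is invertible},\qquad\|E(0)\|\lesssim n^\eps\sqrt N,\qquad\|E(w)-E(0)\|\lesssim n^{3\eps}.
\end{equation}
Let $q_j=\sum_\eta p_j(\eta)$, where $\eta$ runs over the powers of two in $[\eta_N,1]$. By \eqref{eq:inverse} and \eqref{eq:rigid}, $\mathcal R=\cG_{21}(0,1)+\Psi VhU^*\Phi^*$ with a diagonal matrix $h$ satisfying $|h_j|\lesssim q_j$. So $\mathcal R=\mathsf b\,\mathsf C\,\mathsf a^*$ with $\|\mathsf C\|\lesssim1$ and the $n\times(n+m)$ matrices $\mathsf a=(1,\Phi Uq^{1/2})$ and $\mathsf b=(1,\Psi Vq^{1/2})$. By \eqref{eq:schur} and \eqref{eq:Gbound}, $\|\mathsf a\|^2+\|\mathsf b\|^2\lesssim1/\eta_N$. Since $\eta P$ and $\eta Q$ increase with $\eta$, Lemma~\ref{lem:flow} gives $\|P(\eta)^{1/2}JQ(\eta')^{1/2}\|^2\lesssim n^\eps/\min\{\eta,\eta'\}$. Summing over $\eta$ and $\eta'$ we get
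\[
\|\mathsf a^*\mathsf b\|^2\lesssim n^\eps(\log n)^2/\eta_N\le n^{1+2\eps}/N.
\]
Thus $|\omega|\,\|\mathsf C\mathsf a^*\mathsf b\|\lesssim n^{2\eps}/\sqrt N$, which proves invertibility. Further, $\Phi\mathsf U=\mathsf a\iota_1$ and $\Psi\mathsf V=\mathsf b\iota_2$ with $\|\iota_1\|^2+\|\iota_2\|^2\lesssim\eta_N$. Hence
\[
E(w)=\frac{m\rho_*}{\sqrt{n\theta}}\sum_{k\ge0}\iota_1^*\,\mathsf a^*\mathsf b\,(\omega\,\mathsf C\mathsf a^*\mathsf b)^k\iota_2,
\]
and \eqref{eq:E} follows because $\theta\gtrsim1$.

Let $\Omega'\in\mathcal F$ be the event that \eqref{eq:rigid}, \eqref{eq:tilt} and \eqref{eq:E} hold and that $\PP(\Omega^c\,|\,\mathcal F)\le n^{-2}$. It has very high probability. From now on we fix a realization of $\mathcal F$ in $\Omega'$ for each $n$. Then $E(w)$ is deterministic, and it suffices to study the zeros of $f_n$ under $\mathbb Q$.

\emph{Step 4: The size of $E(0)$.} Put $\eta=\eta_N/\sqrt N$ and $J'=U^*JV$. On $\Omega$ we have, by \eqref{eq:theta} and Lemma~\ref{lem:flow},
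\[
\sum_{j,k}p_j(\eta)p_k(\eta)|J'_{jk}|^2=(1+o(1))n\theta,\qquad\sum_jp_j(\eta)=(1+o(1))m\rho_*.
\]
Both sums can be restricted to indices at most $N$. Indeed, $p_k(\eta)\lesssim N^{-1/2}p_k(\eta_N)$ for $k>N$, which settles the second sum. In the first sum, the terms with exactly one index above $N$ contribute $O(N^{-1/2}m\rho_*\eta_N\|T(\eta_N)\|^2)=o(n)$. Those with two such indices contribute $O(N^{-1}m\tau_2(\eta_N))=o(n)$. With $\hat p_j=p_j(\eta)/\sum_{i\le N}p_i(\eta)$ we obtain on $\Omega$
\[
\sum_{j,k\le N}\hat p_j\hat p_k\,|(O_1^*E(0)O_2)_{jk}|^2=1+o(1).
\]
The left-hand side is always at most $\|E(0)\|^2\le n$, and $\mathbb Q(\Omega^c)\lesssim n^{-2}$. Taking the expectation under $\mathbb Q$ gives
\begin{equation}\label{eq:HS}
\|E(0)\|_\HS^2=(1+o(1))N^2.
\end{equation}

\emph{Step 5: The limit.} Fix $l$. The first $l$ columns of $O_i$ have the law of $\Gamma_i(\Gamma_i^*\Gamma_i)^{-1/2}$, where $\Gamma_i$ is an $N\times l$ standard Gaussian matrix, and $\Gamma_i^*\Gamma_i/N\to1$. Given $\Gamma_2$, the matrix $N^{-1}\Gamma_1^*E(0)\Gamma_2$ has independent Gaussian rows with covariance $N^{-2}\Gamma_2^*E(0)^*E(0)\Gamma_2$. This covariance tends to the identity in probability, by \eqref{eq:HS} and $\|E(0)\|=o(N)$. Note that $E(0)$ is real if $\beta=1$. So the upper left $l\times l$ corner of $O_1^*E(0)O_2$ converges to a standard Gaussian matrix $\Gamma$ of type $\beta$. The entries of $O_1^*(E(w)-E(0))O_2$ have second moment $O(n^{6\eps}/N)$. They are holomorphic in $w$, so they tend to zero locally uniformly in probability.

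Now expand in principal minors:
\[
f_n(w)=\sum_{I\subset\{1,\dots,N\}}(-w)^{|I|}\det\big(O_1^*E(w)O_2\big)_{II}\prod_{i\in I}\mu_i^{-1}.
\]
By \eqref{eq:hard} and the previous paragraph, the sum over $I\subset\{1,\dots,l\}$ converges in distribution to the $l\times l$ determinant in \eqref{eq:field}, with $\Gamma$ independent of $\mu^\infty$. Given $\mu$, different terms are orthogonal, because the columns of $O_1$ can be multiplied by independent signs. For $|I|=k$, permutation invariance and Maclaurin's inequality give
\[
\E_{\mathbb Q}\big|\det(O_1^*EO_2)_{II}\big|^2=\binom Nk^{-2}\|{\wedge^k}E\|_\HS^2\le\binom Nk^{-1}\Big(\frac{\|E\|_\HS^2}N\Big)^k\le(2k)^k,\qquad E=E(w).
\]
On the event that $\mu_j\ge\alpha j$ for all $j$, the sum of the remaining terms therefore has conditional second moment at most
\[
\sum_{I\not\subset\{1,\dots,l\}}\big(2|I|\,|w|^2\alpha^{-2}\big)^{|I|}\prod_{i\in I}i^{-2},
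\]
where $I$ runs over finite subsets of $\mathbb N$. This tends to zero as $l\to\infty$, locally uniformly in $w$, since $\sum_{|I|=k}\prod_{i\in I}i^{-2}=\pi^{2k}/(2k+1)!$. The same estimate shows that the limit \eqref{eq:field} exists in probability. Together with \eqref{eq:hard}, we obtain $f_n\to f$ in distribution for the topology of locally uniform convergence.

As $f(0)=1$, Hurwitz's theorem shows that $\sum_\xi\delta_{\sqrt{n\theta}\,\xi}$ converges to the zero process of $f$. The law of $f$ depends only on $\beta$. For $m=n$ and $Y_0=0$ we have $\theta=1/t$, so $\sqrt{n\theta}\,Y$ has i.i.d.\ standard Gaussian entries. Hence the zero process of $f$ is $\Gin_\beta$.\qed

\subsection{Proof of Proposition~\ref{pro:conj}}

Let $W_s$ be the Schur complement for $Y_0-\omega$, and let $W'_s$ be the complex conjugate of the one for $Y_0-\omega'$. Both are driven by the same real Brownian motion. We mark the quantities belonging to $W'$ with a prime, so that we have to bound $\Tr RR'^*$.

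For $x,x'\in\CC^m$ put $y=\Psi(\omega)x$ and $y'=\Psi(\omega')\bar x'$. Then $\|(Y_0-\omega)y\|=\|W_0x\|$ and $\|(Y_0-\omega')y'\|=\|W_0'x'\|$. Applying \eqref{eq:UPim} to $y+y'$ and to $\ii(y-y')$ gives
\begin{equation}\label{eq:trans}
\|W_0x\|+\|W_0'x'\|+\|x-x'\|\gtrsim\|x\|.
\end{equation}
Run $W$ and $W'$ along characteristics $\eta_s$ and $\eta_s'$ that end at arbitrary points of $[n^{-1+\eps},1]$, and put
\[
\cW=\begin{pmatrix}\avg{R^*R'}&\avg{PP'}\\\avg{QQ'}&\avg{RR'^*}\end{pmatrix}.
\]

We first show that $\|Q-Q'\|_\HS^2\gtrsim t^2n$ at time zero. By symmetry assume $\eta_0\le\eta_0'$. Let $x$ be a right singular vector of $W_0$ with singular value $O(t^2)$. Since $\eta_0\gtrsim t^{3/2}$, it is an eigenvector of $Q$ with eigenvalue $(1-o(1))/\eta_0$. Let $x'$ be its projection onto the spectral subspace $\{|W_0'|\le c_1\}$. For a small constant $c_1$, \eqref{eq:trans} gives $\|x-x'\|\gtrsim1$. On the orthogonal complement of this subspace $Q'\le(1+c_1^2/4)^{-1}/\eta_0$. Hence $\|(Q-Q')x\|\gtrsim1$, and \eqref{eq:W0} proves the bound.

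Let $\varkappa=\re\cW_{11}+(\cW_{12}+\cW_{21})/2$ at time zero. The resolvents $\widehat G=(\bH(W_0)-\ii\eta_0)^{-1}$ and $\widehat G'$ have squared Hilbert--Schmidt norms $2mu_0/\eta_0$ and $2mu'_0/\eta'_0$, both at most $2m/t$. Hence
\[
\varkappa=\frac1{2m}\re\Tr\widehat G^*\widehat G'\le\frac1t-\frac1{4m}\|\widehat G-\widehat G'\|_\HS^2\le\frac1t-t^C.
\]
Since $\cW_{22}=\overline{\cW_{11}}$ and $\cW_{12},\cW_{21}>0$, we get $\det(1-s\cW_0)\ge(1-s\varkappa)^2\ge t^C$ for $s\le t$. So $\cW^\circ_s=\cW_0(1-s\cW_0)^{-1}$ and $(1-s\cW_0)^{\pm1}$ have norm at most $t^{-C}$.

By \eqref{eq:ito} and \eqref{eq:contr}, the main terms of $\dd\cW$ add up to $\cW^2\dd s$. Put $\hat\eta=\min\{\eta_s,\eta'_s\}$. The entries of $\cW$ satisfy the bounds listed for $\gamma$ in the proof of Lemma~\ref{lem:flow}, with $\hat\eta$ in place of $\eta$. Let $\Delta=\cW-\cW^\circ$. In the equation for $(1-s\cW_0)\Delta(1-s\cW_0)$ the terms linear in $\Delta$ cancel. Stopping when $\|\Delta\|=\hat\eta^{-1}(n\hat\eta)^{-1/2}$, we obtain $\|\Delta\|\le t^{-C}n^{-1}\hat\eta^{-2}$ as in \eqref{eq:ugamma}. Therefore, with very high probability,
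\[
\int_0^t\Tr\cW\,\dd s=-\log\det(1-t\cW_0)+o(1)\le C|\log t|.
\]
Let $f$ be $\avg{PP'}$ or $\avg{QQ'}$. Its main terms add up to $f\Tr\cW$, and it satisfies the relative bounds listed for $\tau_{2p}$, with $\hat\eta$ in place of $\eta$. It\^o's formula gives $\log f_t=\log f_0+\int_0^t\Tr\cW\,\dd s+o(1)$. Thus, at time $t$ and with very high probability,
\begin{equation}\label{eq:PP}
\avg{P(\eta_1)P'(\eta_2)}+\avg{Q(\eta_1)Q'(\eta_2)}\le t^{-C}
\end{equation}
for all powers of two $\eta_1,\eta_2\in[n^{-1+\eps},1]$.

Finally let $\eta=n^{-1-\eps}$. By the spectral theorem, $|R|\lesssim1+n^{2\eps}\sum_{\eta_1}Q(\eta_1)$ and $|R^*|\lesssim1+n^{2\eps}\sum_{\eta_1}P(\eta_1)$, and the same holds for $R'$. The Cauchy--Schwarz inequality, \eqref{eq:PP} and the bound on $u$ from Lemma~\ref{lem:flow} yield
\[
|\Tr RR'^*|\le\big(\Tr|R||R'|\big)^{1/2}\big(\Tr|R^*||R'^*|\big)^{1/2}\le t^{-C}n^{1+4\eps}\le n^{1+5\eps}.
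\]
This completes the proof.\qed

\end{document}
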